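\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bC{\mathbb C}\def\bN{\mathbb N}\def\bR{\mathbb R}\def\bZ{\mathbb Z}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\fh{\mathfrak h}\def\sq{\mathsf q}\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sv}{sv}\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The Cheeger--M\"uller theorem on filtered manifolds]{Zeta functions and the Cheeger--M\"uller theorem\\ on compact filtered manifolds}
\author{Claude}
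\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the analytic torsion of hypoelliptic de Rham complexes with the Reidemeister torsion. On every closed filtered manifold, their logarithms differ by the integral of a local density. The two torsions are equal when the homogeneous dimension is odd, and on all graded nilmanifolds. The comparison includes the torsions of Rumin--Seshadri and of Haller. On contact three-manifolds we compute the difference exactly: it is a non-zero multiple of the Chern--Hamilton energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The residues of a spectral zeta function are local quantities, but its derivative at the origin is global. Ray and Singer \cite{RaySinger} conjectured that a combination of these derivatives for the Hodge Laplacians computes a topological invariant, the Reidemeister torsion. This was proved by Cheeger and M\"uller \cite{Cheeger,Muller78} and extended in \cite{Muller93,BZ}.

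For hypoelliptic operators the local part of the theory is available. Dave and Haller \cite{DH20} obtained the heat expansion of positive Rockland operators on filtered manifolds. Fischer \cite{Fischer} showed that on a graded nilmanifold the expansion of every Schwartz spectral multiplier reduces to one term, so that the zeta function has a single pole. Determinants have been studied mainly on special models (see \cite{BHY} and references therein) and on contact manifolds. In this paper, we prove a Cheeger--M\"uller theorem on every closed filtered manifold, and in particular on every closed equiregular sub-Riemannian manifold.

Let $M$ be a closed filtered manifold of homogeneous dimension $Q$, with a Riemannian metric $g$. Let $F$ be a flat bundle with a Hermitian metric inducing a flat metric on $\det F$, for instance a unitary flat bundle. Forms with values in $F$ have a degree $\sq$ and a weight $N\geq\sq$. We consider two complexes $(E,D)$ computing $H^*(M;F)$, described in detail in Section \ref{subsec_complexes}.
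\begin{itemize}
\item[(A)] \emph{The weighted de Rham complex}, which exists on every filtered manifold. Let $\cR$ be a positive Rockland differential operator of even order $\nu$ on forms, preserving degree and weight. Let $\Lambda$ be $\cR^{1/\nu}$, made invertible by changing finitely many eigenvalues. We put $W=N-\sq$ and $D=\Lambda^{-W}d\,\Lambda^{W}$. Then $D+D^*$ is a Rockland operator of order one.
\item[(B)] \emph{The Rumin complex}, when the osculating Lie algebras have pure cohomology. This holds for contact structures and for $(2,3,5)$ distributions. We put $W=0$.
\end{itemize}
Let $\sv(D_q)$ be the list of non-zero singular values of $D$ in degree $q$, and set
\begin{equation}\label{eq_zeta}
\zeta(s)=\sum_q(-1)^q\sum_{\sigma\in\sv(D_q)}\sigma^{-s}-\Str\big(W\Lambda^{-s}\big),\qquad \Re s\gg1 .
\end{equation}
The last term, which is absent in case (B), compensates for the determinant of $\Lambda^W$. Harmonic sections define a norm $|\cdot|$ on the line $\det H^*(M;F)=\bigotimes_q(\det H^q(M;F))^{(-1)^q}$. The \emph{analytic torsion} is the norm
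$$
\|\cdot\|_{\rm an}=e^{\zeta'(0)}\,|\cdot| .
$$
For the trivial filtration this is the Ray--Singer norm. In case (B) it is, up to the usual conventions about inverses, the torsion of Rumin--Seshadri \cite{RuSe} and of Haller \cite{Haller22}. We denote the Reidemeister norm by $\|\cdot\|_{\rm R}$.

\begin{theorem}\label{thm_main}
In both cases, $\zeta$ continues meromorphically to a half-plane containing the origin and is holomorphic at the origin. Moreover, the following holds.
\begin{description}
\item[(i) Comparison] There is a continuous function $\alpha$ on $M$, whose value at a point depends only on a finite jet of the data at that point, such that
$$
\log\frac{\|\cdot\|_{\rm an}}{\|\cdot\|_{\rm R}}=\int_M\alpha(x)\,dx .
$$
More precisely, $\alpha$ is a local density in the sense of Definition \ref{def_local}.

\item[(ii) Equality] We have $\|\cdot\|_{\rm an}=\|\cdot\|_{\rm R}$ whenever $Q$ is odd.

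The same equality holds, for every $Q$, on any compact nilmanifold $\Gamma\backslash G$ with $G$ graded. Here $F$ is unitary, $g$ is left-invariant with orthogonal layers and, in case (A), $\cR$ is induced by a homogeneous left-invariant operator.

\item[(iii) Contact three-manifolds] Let $\theta$ be a contact form on a closed three-manifold, with Reeb field $Z$. Assume that $Z$ is a unit normal to $\ker\theta$, that $d\theta$ restricts to the area form of $\ker\theta$, and that $F$ is unitary. Let $\pm|A|$ be the eigenvalues of the Tanaka--Webster torsion $\frac12\mathcal L_Zg$ on $\ker\theta$. Then the torsion of the Rumin complex satisfies
$$
\log\frac{\|\cdot\|_{\rm an}}{\|\cdot\|_{\rm R}}=-\frac{\log2}{8\pi^2}\,\rk(F)\int_M|A|^2\,dx .
$$
\end{description}
\end{theorem}

The step is arbitrary, and the osculating algebras may vary from point to point. Part (ii) applies for instance to all Engel manifolds ($Q=7$) and all quasi-contact manifolds. If $F$ is unitary and $\cR$ is the twist by $F$ of a fixed operator, then $\alpha$ depends on $F$ only through its rank. Hence the quotient of the torsions of two such bundles of equal rank is always a topological invariant.

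Rumin and Seshadri \cite{RuSe} proved that their torsion agrees with that of Ray and Singer on three-dimensional CR Seifert manifolds, and Kitaoka \cite{Kitaoka} treated contact spheres. For contact manifolds, the comparison up to a local term is due to Albin and Quan \cite{AQ}. They constructed the heat kernel uniformly in the sub-Riemannian limit studied by Rumin \cite{Rumin00}. For $(2,3,5)$ distributions, Haller obtained anomaly formulae \cite{Haller22} and proved the equality on nilmanifolds by representation theory \cite{Haller23}.

To our knowledge, no comparison theorem was known for general $(2,3,5)$ distributions or for general filtrations, and the local term on contact three-manifolds had not been determined. Part (iii) shows that the contact torsion equals the Ray--Singer torsion exactly when the Reeb flow is isometric. In particular, the local term in (i) cannot be removed for even $Q$. We do not compute it in higher dimensions.

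Our proof uses the classical Cheeger--M\"uller theorem and works at a single scale $\eps$. We discard the frequencies above $1/\eps$ in the hypoelliptic complex and in the de Rham complex of a rescaled metric $g_\eps$, and we join the two by a smoothing chain map. Its mapping cone has a spectral gap which is uniform in $\eps$. The difference of the truncated torsions is therefore expressed by traces of \emph{smooth} spectral multipliers, and these have local expansions. On a nilmanifold the expansions have one term, as in \cite{Fischer}.

Several ingredients have antecedents. Mapping cones and constant terms of asymptotic expansions are central in the work of Burghelea, Friedlander and Kappeler on torsion \cite{BFK}. Bounded homotopy equivalences were used to compare spectra near zero by Gromov--Shubin \cite{GS} and Rumin \cite{Rumin99}. Conjugation by powers of $\Lambda$ comes from \cite{Rumin99,DH22}. Section \ref{sec_asymptotics} is an elementary substitute for the calculi of \cite{vEY,FM}.

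\medskip

Section \ref{sec_prelim} contains the preliminaries and Section \ref{sec_asymptotics} the asymptotics of traces. Parts (i) and (ii) are proved in Section \ref{sec_zeta}, and Part (iii) in Section \ref{sec_contact}.

\medskip
\noindent\textbf{Convention:} $\Str=\Tr(-1)^{\sq}$ is the supertrace, and $\tr$, $\str$ are fibrewise traces. The measure $dx$ is the volume of $g$. Constants are independent of $\eps\in(0,1]$ and of $x\in M$.

\section{Preliminaries on filtered manifolds and torsion}\label{sec_prelim}

\subsection{Filtered manifolds}

A filtration of $M$ is a flag of subbundles $0=T^0\subset T^1\subset\dots\subset T^r=TM$ whose sections satisfy $[T^i,T^j]\subset T^{i+j}$. Let $V_j$ be the orthogonal complement of $T^{j-1}$ in $T^j$. An \emph{adapted frame} is a local orthonormal frame $X_1,\dots,X_n$ with $X_i\in V_{\upsilon_i}$. We have $Q=\sum\upsilon_i$.

The order of a differential operator is always computed by giving order $\upsilon_i$ to $X_i$. Its principal part at $x$ is an invariant operator on the osculating graded group. The operator is \emph{Rockland} if these principal parts are injective on the smooth vectors of every non-trivial irreducible unitary representation. Positive Rockland operators exist on every Hermitian bundle. One example is $\sum_j\sum_Y(\nabla_Y^{\nu/2j})^*\nabla_Y^{\nu/2j}$, where $\nu=2\,r!$ and $Y$ runs over finitely many fields spanning $V_j$. If $T^1$ generates the filtration, a horizontal Laplacian will do.

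The covector dual to $X_i$ has weight $\upsilon_i$, and weights add under exterior products. This defines $N$. The bracket condition gives
\begin{equation}\label{eq_d}
d=\sum_{j\geq0}d_{(j)},\qquad d_{(j)}\ \mbox{raises the weight by $j$ and has order at most $j$.}
\end{equation}

\subsection{The two complexes}\label{subsec_complexes}

Fix a smooth, even, positive function $w$ with $w(t)=1$ for $|t|\leq\frac12$ and $w(t)=|t|$ for $|t|\geq2$. For a positive Rockland differential operator $\cR$ of even order $\nu$, we set
$$
\Lambda_\eps=w(\eps\cR^{1/\nu}),\qquad \Lambda=\Lambda_1 .
$$
This completes the definition of (A).

In case (B), we assume that the bundle map $d_{(0)}$ has constant rank and that $E=\ker d_{(0)}\cap\ker d_{(0)}^*$ has a single weight in each degree. Let $\Pi_E$ be the orthogonal projection onto $E$, let $h_0$ be the Moore--Penrose inverse of $d_{(0)}$, and let $b=d-d_{(0)}$. As $b$ raises weights, the formulae
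$$
\iota=(1+h_0b)^{-1}|_E,\qquad \pi=\Pi_E(1+bh_0)^{-1},\qquad h=(1+h_0b)^{-1}h_0,\qquad D=\Pi_E\,d\,\iota
$$
involve finite geometric series. They define differential operators which decompose as in \eqref{eq_d}. The maps $\iota$ and $\pi$ are chain maps, and (see \cite{Rumin99,DH22})
\begin{equation}\label{eq_homotopy}
\pi\iota=1,\qquad 1-\iota\pi=dh+hd .
\end{equation}
The operator $D_q$ raises the weight by an integer $k_q\geq1$. Let $\kappa$ be a common multiple of the $k_q$.

We take the following facts from the literature.

\begin{theorem}[\cite{Rumin99,DH22,DH20}]\label{thm_known}
\begin{enumerate}
\item $\cR$ has an orthonormal basis of smooth eigensections, and its eigenvalue counting function grows polynomially. If $P$ is a differential operator of order at most $k$, then $\Lambda^{s-k}P\Lambda^{-s}$ is bounded on $L^2$ for all $s\in\bR$.
\item In case (A), $D+D^*$ has an orthonormal basis of smooth eigensections, and
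$\|\Lambda^ku\|_{L^2}\leq C_k(\|(D+D^*)^ku\|_{L^2}+\|u\|_{L^2})$ for all $k\in\bN$.
\item In case (B), $\Delta_q=(D_{q-1}D_{q-1}^*)^{\kappa/k_{q-1}}+(D_q^*D_q)^{\kappa/k_q}$ is a positive Rockland operator of order $2\kappa$.
\end{enumerate}
\end{theorem}

Indeed, by \cite{DH20}, $\Lambda^s$ is an invertible operator of order $s$ in the Heisenberg calculus. By \cite{Rumin99,DH22}, the graded principal parts of the de Rham and Rumin complexes are exact on the smooth vectors of every non-trivial irreducible representation. So $D+D^*$ in (2) and $\Delta_q$ in (3) are Rockland, and Rockland operators have left parametrices in the calculus \cite{DH22}.

We also use the Cheeger--M\"uller theorem in the form proved in \cite{BZ}: \emph{if the metric on $\det F$ is flat, the Ray--Singer norm of every Riemannian metric equals $\|\cdot\|_{\rm R}$.}

\subsection{Truncated torsion}

Put
$$
\ell(t)=\log\frac{|t|}{w(t)},\qquad \chi(t)=t\,\ell'(t).
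$$
Both functions vanish for $|t|\geq2$. Near the origin, $\ell=\log|t|$ and $\chi=1$.

Let $\partial$ be the differential of a Hermitian complex such that $\partial+\partial^*$ has discrete spectrum, and let $\fh\neq0$ belong to the determinant line of its cohomology. The \emph{truncated torsion} is
$$
T(\partial)=\log|\fh|-\sum_q(-1)^q\sum_{\sigma\in\sv(\partial_q)}\ell(\sigma).
$$
The element $\fh$ is always transported by the chain maps under consideration. Each $\sigma\in\sv(\partial_q)$ is an eigenvalue of $|\partial+\partial^*|$ in degrees $q$ and $q+1$. Hence, for even compactly supported $\psi$,
\begin{equation}\label{eq_Strq}
\sum_q(-1)^q\sum_{\sigma\in\sv(\partial_q)}\psi(\sigma)=-\Str'\big(\sq\,\psi(\partial+\partial^*)\big),
\end{equation}
where the prime means that the kernel is omitted.

\begin{lemma}\label{lem_mellin}
Let $(\sigma_i)$ be positive numbers with polynomial counting function, let $(c_i)$ be bounded, and let $k\geq1$. Suppose that, as $\eps\to0$,
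$$
-\sum_ic_i\,\ell(\eps^k\sigma_i)=\sum_{j=1}^{L}a_j\eps^{-j}+a\log\eps+a_0+O(\eps).
$$
Then $z(s)=\sum c_i\sigma_i^{-s}$ continues meromorphically to $\Re s>-1/k$, is holomorphic at $0$, and $z'(0)=a_0$.
\end{lemma}

\begin{proof}
The Mellin transform of the left-hand side in the variable $\eps^k$ is $z(s)m(s)$, where $m(s)=-\int_0^\infty\ell(t)t^{s-1}dt$ differs from $s^{-2}$ by an entire function. The expansion continues this transform to $\Re s>-1/k$, with polar part $-(a/k)s^{-2}+a_0s^{-1}$ at the origin.
\end{proof}

\begin{lemma}\label{lem_variation}
Let $\partial_t=G_t\partial G_t^{-1}$, where $G_t$ preserves the degree and is smooth in $t$. Assume that $B_t=\dot G_tG_t^{-1}$ is symmetric, with range in a fixed finite-dimensional space of smooth vectors. Then
$$
\frac d{dt}T(\partial_t)=\Str\big(B_t\,\chi(\partial_t+\partial_t^*)\big).
$$
\end{lemma}

\begin{proof}
The kernel has constant dimension and locally only finitely many singular values contribute, so first order perturbation theory applies. We have $\dot\partial_t=[B_t,\partial_t]$. A pair of unit singular vectors with $\partial_te=\sigma e'$ and $\deg e=q$ therefore contributes
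$$
-(-1)^q\ell'(\sigma)\,\Re\langle\dot\partial_te,e'\rangle=(-1)^q\chi(\sigma)\big(\langle B_te,e\rangle-\langle B_te',e'\rangle\big).
$$
Harmonic vectors minimise the norm in their class. So the derivative of $\log|\fh|$ is the supertrace of the compression of $B_t$ to the kernel.
\end{proof}

Let $f:(C,\partial)\to(C',\partial')$ be a chain map. On the cone, which is $C^{q+1}\oplus C'^{\,q}$ in degree $q$, we set
$$
c_t(a,b)=(-\partial a,\ tfa+\partial'b),\qquad \cC_t=c_t+c_t^* ,
$$
and we denote by $\Pi'$ the projection onto $C'$.

\begin{lemma}\label{lem_cone}
If $C$ and $C'$ are finite-dimensional and $f$ is a quasi-isomorphism, then
$$
T(\partial')-T(\partial)=\Str\big(\sq\,\ell(\cC_1)\big)-\int_0^1\Str\big(\Pi'\,(\chi(\cC_t)-\chi(\cC_0))\big)\frac{dt}t .
$$
\end{lemma}

\begin{proof}
For $t>0$ the cone is acyclic, and we take $\fh=1$ for it. Let $e=\Str\Pi'=\Str(\Pi'\chi(\cC_0))$ be the Euler characteristic of $C'$. Write $T_{\log}$ for $T$ with $\ell$ replaced by $\log$. This is the logarithm of the usual torsion norm, so its multiplicativity \cite{Milnor} gives
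$$
T_{\log}(c_t)=T_{\log}(\partial')-T_{\log}(\partial)+e\log t .
$$
By \eqref{eq_Strq}, $T(c_t)-T_{\log}(c_t)=-\Str(\sq\log w(\cC_t))$, which is continuous at $t=0$. Hence $T(c_t)-e\log t$ tends to $T(\partial')-T(\partial)$ as $t\to0$. Since $c_t=t^{\Pi'}c_1t^{-\Pi'}$, Lemma \ref{lem_variation} gives $t\frac d{dt}T(c_t)=\Str(\Pi'\chi(\cC_t))$. We integrate over $(0,1]$ and apply \eqref{eq_Strq} to $T(c_1)$.
\end{proof}

\section{Asymptotics}\label{sec_asymptotics}

We need an algebra of operators depending on $\eps$ which contains the spectral multipliers of both elliptic and Rockland operators.

\subsection{Rescaling}

An \emph{$\eps$-differential operator} is a finite sum of terms $\eps^kP$, with $P$ a differential operator of order at most $k$. On each bundle we choose an operator $\cR$ and set
$$
\|u\|_k=\eps^{-Q/2}\|\Lambda_\eps^ku\|_{L^2},\qquad k\in\bZ .
$$
For $k\geq0$, $\Lambda_\eps^k$ is comparable with $1+\eps^k\Lambda^k$. By Theorem \ref{thm_known} (1), this family of norms is uniformly equivalent to the family of seminorms $\|Pu\|_0$, where $P$ is $\eps$-differential.

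A family of operators $A=(A_\eps)$ is \emph{regular} if for each $k$ there are $k'$ and $C$ such that $\|Au\|_k\leq C\|u\|_{k'}$, and the same holds for $A^*$. It is \emph{smoothing} if $\|Au\|_k\leq C_k\|u\|_{-k}$ for all $k$. Regular families form an algebra, in which the smoothing ones form a two-sided ideal.

Around $x$ we use the coordinates $v\mapsto\exp(\sum v_iX_i)(x)$, where the adapted frame is taken from a fixed finite collection. Bundles are trivialised by orthonormal frames respecting degree and weight. These coordinates are privileged \cite{CP}: if $X_i=\sum_ka_{ik}(v)\,\partial/\partial v_k$, then the Taylor series of $a_{ik}$ contains only monomials of weighted degree at least $\upsilon_k-\upsilon_i$. As $(a_{ik}(0))$ is the identity matrix, the inverse matrix has the same property.

The \emph{rescaled chart} is obtained by composing with $v\mapsto\eps\cdot v=(\eps^{\upsilon_i}v_i)_i$. In it, $\eps^{\upsilon_i}X_i$ has the coefficients $\eps^{\upsilon_i-\upsilon_k}a_{ik}(\eps\cdot v)$. These have Taylor expansions in $\eps$ whose terms are polynomials in $v$, and whose remainders are polynomially bounded in $v$ with all their derivatives. Conversely, $\partial/\partial v_k$ is a combination of the $\eps^{\upsilon_i}X_i$ with coefficients of the same kind. On a fixed small ball of the rescaled chart, Sobolev embeddings therefore hold uniformly. In particular, if $K$ is smoothing, then $\eps^QK(\cdot,\cdot)$ is bounded there with all its derivatives.

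Fix a cut-off $\beta$ in the unscaled chart, with values in $[0,1]$ and equal to $1$ on a ball around $0$. For a vector-valued $f\in\cS=\cS(\bR^n)$, we define a section and a function on $M$ by
$$
Jf=\beta(v)f(\eps^{-1}\cdot v),\qquad
\rho=\Big(1+\eps^{-p}\big(1-\beta+\beta\textstyle\sum_iv_i^{p/\upsilon_i}\big)\Big)^{1/p},\qquad p=2\,r! .
$$
Both depend on $x$ and $\eps$. A non-empty product of fields $\eps^{\upsilon_i}X_i$ applied to $\rho^p$ gives $O(\rho^{p-1})$. By the chain rule, the same product applied to $\rho$ gives a bounded function. We also note that $\|\rho^kJf\|_k$ is bounded by a Schwartz seminorm of $f$, and that $\|Jf\|_0\to\|f\|_{L^2}$ as $\eps\to0$.

\subsection{Admissible families}

\begin{definition}
A family $A$ is \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item $A$ and all its iterated commutators with $\rho$ are regular, uniformly in $x$.
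\item There are operators $A_{j,x}$ on $\cS$, equicontinuous in $x$, such that for all $L,k$ there is a Schwartz seminorm $|\cdot|_{L,k}$ with
$$
\Big\|AJf-\sum_{j<L}\eps^jJA_{j,x}f\Big\|_k\leq\eps^L|f|_{L,k}.
$$
\end{enumerate}
The formal series $\hat A_x=\sum\eps^jA_{j,x}$ is unique, and is called the \emph{model} of $A$ at $x$.
\end{definition}

Admissible families form an algebra, and $A\mapsto\hat A_x$ is multiplicative. By Taylor's formula, $\eps$-differential operators are admissible.

\begin{lemma}\label{lem_inverse}
If $A$ is admissible and has a regular inverse, then $A^{-1}$ is admissible, with model $\hat A_x^{-1}$. Each constant in its estimates is polynomially bounded in terms of finitely many admissibility constants of $A$ and regularity constants of $A^{-1}$.
\end{lemma}

\begin{proof}
Property (1) follows from $[\rho,A^{-1}]=-A^{-1}[\rho,A]A^{-1}$.

We show that $A_{0,x}$ is invertible on $\cS$. If $A_{0,x}f=0$, then $\|Jf\|_0\leq C\|AJf\|_k=O(\eps)$, so $f=0$. Now let $f\in\cS$ and $u_\eps=A^{-1}Jf$. Commuting $\rho^k$ through $A^{-1}$, we see that each $\|\rho^ku_\eps\|_k$ is bounded by a seminorm of $f$. Let $\beta'$ be a cut-off equal to $1$ near $0$ and supported in $\{\beta=1\}$, and write $\beta'u_\eps=Jf_\eps$, where $f_\eps$ is $\beta'u_\eps$ read in the rescaled chart. Then $(f_\eps)$ is bounded in $\cS$. Moreover $\|u_\eps-Jf_\eps\|_k=O(\eps)$, because $\rho\geq c/\eps$ where $\beta'\neq1$. Along a sequence $\eps\to0$, $f_\eps$ converges in $\cS$ to some $f_0$. Passing to the limit in $Au_\eps=Jf$ gives $A_{0,x}f_0=f$. The seminorms of $f_0$ are bounded by seminorms of $f$, uniformly in $x$.

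Hence $\hat A_x$ has a formal inverse $\sum\eps^jB_j$, and $AJ\sum_{j<L}\eps^jB_jf=Jf+O(\eps^L)$ in every norm. Applying $A^{-1}$ gives (2). Each estimate was obtained by composing finitely many of the given ones, which proves the last assertion.
\end{proof}

A symmetric regular family $\cD$ is \emph{uniformly hypoelliptic} if each $\cD_\eps$ has an orthonormal basis of smooth eigensections and, for each $k$, there are $k'$ and $C$ with
$$
\|u\|_k\leq C\|(1+\cD^2)^{k'}u\|_0 .
$$
The norms on the right are then uniformly equivalent, as a family, to the $\|\cdot\|_k$. Consequently $\psi(\cD)$ is regular for bounded $\psi$, with constants $O(\sup|\psi|)$, and it is smoothing for rapidly decreasing $\psi$. Adding a symmetric smoothing family preserves uniform hypoellipticity, since it changes each power of $\cD$ by a smoothing family.

\begin{lemma}\label{lem_multiplier}
Let $\cD$ be admissible and uniformly hypoelliptic. For $\psi\in\cS(\bR)$, the family $\psi(\cD)$ is admissible and smoothing, and each of its constants is bounded by a Schwartz seminorm of $\psi$. It is still admissible if all the derivatives of $\psi$ are $O((1+|t|)^a)$ for one fixed $a$.
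\end{lemma}

\begin{proof}
By Lemma \ref{lem_inverse}, $(\cD-z)^{-1}$ is admissible, with constants polynomial in $|z|$ and $|\Im z|^{-1}$. The first assertion follows from the Helffer--Sj\"ostrand formula \cite[Chapter 8]{DS}
$$
\psi(\cD)=\frac1\pi\int_{\bC}\bar\partial\tilde\psi(z)\,(\cD-z)^{-1}\,d^2z ,
$$
where $\tilde\psi$ is an almost analytic extension. For the second, write $\psi=\psi_L(t)(1+t^2)^L$. Any given estimate for $\psi_L(\cD)$ involves one Schwartz seminorm of $\psi_L$, which is finite when $L$ is large.
\end{proof}

In particular, every power of $\Lambda_\eps$ is admissible, being a function of $\eps^\nu\cR$.

\subsection{Expansions of traces}

The next lemma allows us to integrate asymptotic expansions over non-compact sets of parameters.

\begin{lemma}\label{lem_interp}
Suppose that $|b(\eps)|\leq B_0$ and $|b(\eps)-\sum_{j<L}b_j\eps^j|\leq B_1\eps^L$ on $(0,1]$, where $0<B_0\leq B_1$. Then, for $i<L$,
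$$
|b_i|+\sup_\eps\ \eps^{-i}\Big|b(\eps)-\sum_{j<i}b_j\eps^j\Big|\leq C_L\,B_0^{1-i/L}B_1^{i/L}.
$$
\end{lemma}

\begin{proof}
Let $\eps_0=(B_0/B_1)^{1/L}$. The polynomial $\sum_{j<L}b_j\eps^j$ is bounded by $2B_0$ on $(0,\eps_0]$, so $|b_j|\leq C_LB_0\eps_0^{-j}$. To bound the remainder, use the second hypothesis for $\eps\leq\eps_0$ and the first for $\eps\geq\eps_0$.
\end{proof}

\begin{proposition}\label{prop_trace}
Let $K$ be admissible and smoothing. There are continuous functions $\alpha_j$ on $M$ such that, for every $L$,
$$
\eps^Q\tr K(x,x)=\sum_{j<L}\eps^j\alpha_j(x)+O(\eps^L).
$$
The implied constant is bounded linearly by finitely many constants of $K$.
\end{proposition}

\begin{proof}
Let $\gamma$ be a radial cut-off with small support and $\gamma(0)=1$. Consider the matrix
$$
b(\eps,\xi)=\big(KJ(\gamma e^{i\xi\cdot v})\big)(x).
$$
It is the Fourier transform of $\gamma$ times the kernel of $K$ at $(0,v)$ in the rescaled chart. So it decreases rapidly in $\xi$, uniformly in $\eps$, and $\eps^QK(x,x)=(2\pi)^{-n}\int b\,d\xi$. By admissibility, $b$ has an expansion in $\eps$ whose remainders grow polynomially in $\xi$. By Lemma \ref{lem_interp}, the coefficients and the remainders in fact decrease rapidly. Integration gives the expansion, with
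\begin{equation}\label{eq_alphaj}
\alpha_j(x)=(2\pi)^{-n}\int\tr\big(K_{j,x}(\gamma e^{i\xi\cdot v})\big)(0)\,d\xi .
\end{equation}
The $\alpha_j$ are continuous because the expansion is uniform in $x$.
\end{proof}

\subsection{Local densities}

If $P$ decomposes as in \eqref{eq_d}, then $P_\eps=\eps^NP\eps^{-N}$ is $\eps$-differential. We call \emph{generators} the following $\eps$-differential operators and their adjoints: $d_\eps$, the projections onto given degree and weight, $\eps^\nu\cR$ in case (A), and $D_\eps$, $\iota_\eps$ in case (B). For a generator $P$, each $P_{i,x}$ is a differential operator with polynomial coefficients. It is described by finitely many numbers, which depend on a finite jet of the data at $x$. We give these numbers the weight $i$.

\begin{definition}\label{def_local}
A \emph{local density} is a rule assigning to the data a continuous function $\alpha$ on $M$, with the following properties.
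\begin{enumerate}
\item $\alpha(x)$ is a homogeneous polynomial of weight $Q$ in the numbers describing the $P_{i,x}$ for $i\geq1$. Its coefficients depend only on the $P_{0,x}$. Here $P$ runs over the generators.
\item $\alpha=0$ if $Q$ is odd.
\end{enumerate}
\end{definition}

For fixed $P_{0,x}$, the polynomials in (1) form a finite-dimensional space. Thus (1) is preserved by pointwise limits, and in particular by convergent integrals over auxiliary parameters.

\begin{lemma}\label{lem_local}
Suppose that the family $K$ in Proposition \ref{prop_trace} is built from the generators by sums, products, and the operations of Lemmata \ref{lem_inverse} and \ref{lem_multiplier}. Then $\alpha_Q$ is a local density.
\end{lemma}

\begin{proof}
The model of $K$ is obtained from the models of the generators by sums, products, inverses and integrals of formal series. With \eqref{eq_alphaj}, this gives (1).

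Let $Uf(v)=(-1)^Nf((-1)\cdot v)$. Every generator satisfies $UP_{i,x}U=(-1)^iP_{i,x}$, as one sees by replacing $\eps$ with $-\eps$ in its Taylor series. Here we use \eqref{eq_d} and the fact that $\nu$ is even. This relation is preserved by all our operations, so it holds for $K$. The right-hand side of \eqref{eq_alphaj} is unchanged when $K_{j,x}$ is conjugated by $U$. Hence $\alpha_j=(-1)^j\alpha_j$.
\end{proof}

For two functions of $\eps$, we write $a\approx b$ if there are constants $c_j,c$ and a local density $\alpha$ with
$$
a(\eps)-b(\eps)=\sum_{j=1}^{Q}c_j\eps^{-j}+c\log\eps+\int_M\alpha\,dx+O(\eps)\qquad\mbox{as }\eps\to0 .
$$
Thus $\Tr K\approx0$ for $K$ as in Lemma \ref{lem_local}. Multiplying $\fh$ by a power of $\eps$ does not affect a truncated torsion modulo $\approx$.

\section{Zeta functions and torsion}\label{sec_zeta}

We fix a non-zero $\fh\in\det H^*(M;F)$.

\subsection{The Riemannian side}

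Let $g_\eps=\bigoplus_j\eps^{-2j}g|_{V_j}$. The map $\eps^N$ identifies the de Rham complex of $g_\eps$ isometrically with $d_\eps$ equipped with $\|\cdot\|_0$. Put $\cD'_\eps=d_\eps+d_\eps^*$. On a fixed ball of each rescaled chart, this operator is uniformly elliptic, with coefficients bounded in $C^\infty$. Interior elliptic estimates, integrated over the centre $x$, show that $\cD'$ is uniformly hypoelliptic.

\begin{proposition}\label{prop_riem}
We have $T(d_\eps)\approx\log\|\fh\|_{\rm R}$.
\end{proposition}

\begin{proof}
For $u\in(0,1]$, let $b(\eps,u,x)=\eps^Q\str\big(\sq\,\chi(u\cD'_\eps)\big)(x,x)$. By finite propagation speed, $b$ depends only on the coefficients of $\cD'_\eps$ on a fixed ball of the rescaled chart, up to a uniform error $O(u^\infty)$. The square of $\cD'_\eps$ has a scalar principal symbol. So the usual semiclassical functional calculus \cite[Chapter 8]{DS}, with parameter $u$, gives for every $I$
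$$
b(\eps,u,x)=\sum_{i<I}u^{i-n}a_i(\eps,x)+r_I(\eps,u,x),\qquad |r_I|\leq C_Iu^{I-n}.
$$
That principal symbol equals $|\xi|^2$ at $v=0$. Hence $a_i$ is a universal polynomial in the derivatives at $v=0$ of the coefficients of $\cD'_\eps$. It is therefore a polynomial in $\eps$. It is even in $\eps$, since it is invariant under conjugation by $U$. Thus its coefficient of $\eps^Q$ is a local density.

We apply the Cheeger--M\"uller theorem to $g_\eps$, and Lemma \ref{lem_mellin} in the variable $u$. This shows that $\log\|\fh\|_{\rm R}$ is the constant term of $T(u\,d_\eps)$ as $u\to0$. By \eqref{eq_Strq}, $u\frac d{du}T(u\,d_\eps)$ differs from $\eps^{-Q}\int_Mb\,dx$ by a constant, which contributes only a multiple of $\log u$. Therefore, for $I>n$,
$$
T(d_\eps)-\log\|\fh\|_{\rm R}=\eps^{-Q}\int_M\Big(\sum_{i<I,\ i\neq n}\frac{a_i(\eps,x)}{i-n}+\int_0^1r_I(\eps,u,x)\frac{du}u\Big)dx .
$$

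The Schwartz seminorms of $\chi(u\,\cdot)$ grow polynomially in $1/u$. By Lemma \ref{lem_multiplier} and Proposition \ref{prop_trace}, $r_I$ has an expansion in $\eps$ with remainder $O(\eps^{Q+2}u^{-a})$, where $a$ is independent of $I$. For $I$ large, Lemma \ref{lem_interp} shows that its coefficients up to order $Q$ are $O(u)$, and that the corresponding remainder is $O(\eps^{Q+1}u)$. We integrate in $u$ and conclude with Lemma \ref{lem_local}.
\end{proof}

\subsection{Comparison at one scale}

We define the rescaled hypoelliptic complex by
$$
\partial_\eps=\Lambda_\eps^{-W}d_\eps\Lambda_\eps^W\quad\mbox{in case (A)},\qquad
\partial_\eps=D_\eps=\bigoplus_q\eps^{k_q}D_q\quad\mbox{in case (B)},
$$
and put $\cD_\eps=\partial_\eps+\partial_\eps^*$. In case (A) we also set $\iota_\eps=\Lambda_\eps^W$, $\pi_\eps=\Lambda_\eps^{-W}$ and $h_\eps=0$. In both cases these families and their adjoints are admissible, and $\iota_\eps,\pi_\eps$ are chain maps between $\partial_\eps$ and $d_\eps$ which satisfy \eqref{eq_homotopy}.

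\begin{lemma}
The family $\cD$ is uniformly hypoelliptic.
\end{lemma}

\begin{proof}
In case (B), $D$ and $D^*$ commute with $\Delta=\bigoplus\Delta_q$, and $\eps^{2\kappa}\Delta\leq(1+\cD_\eps^2)^\kappa$. The claim follows from Theorem \ref{thm_known} (3), taking $\cR=\Delta$ on $E$.

In case (A), $\eps D$ is regular and $\eps(D+D^*)$ is uniformly hypoelliptic, by Theorem \ref{thm_known} (1) and (2). It suffices to show that $\partial_\eps-\eps D$ is smoothing. We have $\eps D=(\eps\Lambda)^{-W}d_\eps(\eps\Lambda)^W$. Let $P$ be the block of $d_\eps$ from $\{W=b\}$ to $\{W=a\}$, so that $a,b\geq0$. The corresponding block of $\partial_\eps-\eps D$ is
$$
\Lambda_\eps^{-a}P\,\big[\Lambda_\eps^b-(\eps\Lambda)^b\big]+\big[(\eps\Lambda\Lambda_\eps^{-1})^a-1\big]\,(\eps\Lambda)^{-a}P(\eps\Lambda)^b .
$$
The two brackets are uniformly bounded functions of $\cR$ which vanish where $\eps\cR^{1/\nu}\geq2$. They are therefore smoothing, and they are multiplied by regular families.
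\end{proof}

\begin{proposition}\label{prop_compare}
We have $T(\partial_\eps)\approx T(d_\eps)$.
\end{proposition}

\begin{proof}
We drop the index $\eps$. Consider the smoothing chain maps
$$
f=\chi(\cD')\,\iota\,\chi(\cD),\qquad f^-=\chi(\cD)\,\pi\,\chi(\cD').
$$
They induce the same maps on cohomology as $\iota$ and $\pi$. The operator $k=\partial^*\cD^{-2}(1-\chi^2)(\cD)$ is uniformly bounded on $L^2$, and $1-\chi^2(\cD)=\partial k+k\partial$. Define $k'$ in the same way for $d$. By \eqref{eq_homotopy}, we have $1-f^-f=\partial H+H\partial$ and $1-ff^-=dH'+H'd$, where
$$
H=k+\chi(\cD)\,\pi k'\iota\,\chi(\cD),\qquad H'=k'+\chi(\cD')\,(h+\iota k\pi)\,\chi(\cD').
$$
The operators $f,f^-,H,H'$ are uniformly bounded on $L^2$.

We claim that the cone of $f$ has a uniform spectral gap. Let $c_1(a,b)=0$, that is, $\partial a=0$ and $fa+db=0$. Put $a'=f^-b-Ha$ and $b'=b-fa'$. Then $-\partial a'=a$ and $db'=0$, so
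$$
(a,b)=c_1\big(a'+f^-b',\ H'b'\big).
$$
Every cycle thus has a primitive whose norm is at most a fixed multiple of its own. Hence $|\cC_1|\geq c$ for some $c>0$ independent of $\eps$.

Consider the finite-dimensional subcomplexes on which $|\cD|\leq2$ and $|\cD'|\leq2$. The maps $f$ and $f^*$ act between them and vanish on their orthogonal complements. On these complements $\cC_t=\cC_0$ has no spectrum in $[-2,2]$. So the formula of Lemma \ref{lem_cone} holds for $T(d)-T(\partial)$. It remains to expand its two terms.

The family $\cC_t=\cC_0+t(f+f^*)$ is admissible and uniformly hypoelliptic, uniformly for $t\in[0,1]$. Because of the gap, $\ell(\cC_1)=\ell_1(\cC_1)$ for any $\ell_1\in C_c^\infty(\bR)$ equal to $\ell$ outside $(-c,c)$. Thus $\Str(\sq\,\ell(\cC_1))\approx0$. The density so obtained does not change when $c$ is decreased, so it does not depend on the size of the gap.

Finally, by the resolvent identity,
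$$
\frac{\chi(\cC_t)-\chi(\cC_0)}t=-\frac1\pi\int_{\bC}\bar\partial\tilde\chi(z)\,(\cC_t-z)^{-1}(f+f^*)(\cC_0-z)^{-1}\,d^2z .
$$
This family is admissible and smoothing, uniformly for $t\in(0,1]$. By Proposition \ref{prop_trace} and Lemma \ref{lem_local}, the integral in Lemma \ref{lem_cone} is also $\approx0$.
\end{proof}

\subsection{Proof of Parts (i) and (ii)}

Propositions \ref{prop_riem} and \ref{prop_compare} give
\begin{equation}\label{eq_key}
T(\partial_\eps)\approx\log\|\fh\|_{\rm R}.
\end{equation}
We now relate the left-hand side to $\zeta$.

\subsubsection{Case (B)}
Let $s_q(\eps)=\sum_{\sigma\in\sv(D_q)}\chi(\eps^{k_q}\sigma)$. We have
\begin{equation}\label{eq_sq}
s_q+s_{q-1}+\dim H^q(M;F)=\Tr\big(\chi(\cD_\eps)|_{E^q}\big).
\end{equation}
By Proposition \ref{prop_trace} and induction on $q$, each $s_q$ has an expansion in integer powers of $\eps$. Now $k_qs_q=\eps\frac d{d\eps}\sum_\sigma\ell(\eps^{k_q}\sigma)$, so Lemma \ref{lem_mellin} applies in each degree. It gives the continuation of $\zeta$ and shows that the constant term of $T(\partial_\eps)$ is $\log\|\fh\|_{\rm an}$. Comparing constant terms in \eqref{eq_key} proves (i).

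\subsubsection{Case (A)}
We interpolate between $\partial_\eps$ and $\eps D$. For $\delta\in[\eps,1]$,
$$
\frac\eps\delta\,\partial_\delta=\eps\,G_\delta\,d\,G_\delta^{-1},\qquad\mbox{where}\quad G_\delta=(\Lambda_\delta/\delta)^{-W}.
$$
Moreover $\delta\,\dot G_\delta G_\delta^{-1}$ equals $B_\delta:=W\chi(\delta\cR^{1/\nu})$, which is an admissible smoothing family in the parameter $\delta$. Lemma \ref{lem_variation} gives
\begin{equation}\label{eq_interpolate}
T(\eps D)-T(\partial_\eps)\approx\int_\eps^1\Str B_\delta\,\frac{d\delta}\delta+\int_\eps^1\Phi\Big(\frac\eps u,u\Big)\frac{du}u,\qquad
\Phi(\delta,u)=\Str\big((\chi-1)(u\cD_\delta)\,B_\delta\big).
\end{equation}
The first integral is $\Str\big(W\log(\Lambda_\eps/\eps\Lambda)\big)$. For small $\eps$ we have $\Lambda_\eps=w(\eps\Lambda)$, so it equals $-\Str(W\ell(\eps\Lambda))$.

For the second, write $\chi(t)-1=t^L\chi_L(t)$ with $\chi_L$ bounded. Then
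$$
(\chi-1)(u\cD_\delta)B_\delta=u^L\chi_L(u\cD_\delta)\,\cD_\delta^LB_\delta
$$
is smoothing with constants $O(u^L)$, for every $L$. It is also admissible, with constants polynomial in $1/u$. Proposition \ref{prop_trace} and Lemma \ref{lem_interp} give, for every $L$,
$$
\Phi(\delta,u)=\sum_{j\leq Q}\delta^{j-Q}\int_M\alpha_j(u,x)\,dx+O(\delta u^L),\qquad \alpha_j(u,x)=O(u^L).
$$
Hence the second integral in \eqref{eq_interpolate} equals
$$
\sum_{j\leq Q}\eps^{j-Q}\int_M\int_0^1u^{Q-j}\alpha_j(u,x)\frac{du}u\,dx+O(\eps),
$$
which is $\approx0$ by Lemma \ref{lem_local}. Together with \eqref{eq_key}, this yields
$$
T(\eps D)+\Str\big(W\ell(\eps\Lambda)\big)\approx\log\|\fh\|_{\rm R}.
$$
Up to the constant $\log|\fh|$, the left-hand side is the sum in Lemma \ref{lem_mellin} associated with $z=\zeta$. That lemma gives the continuation of $\zeta$ and proves (i).

\subsubsection{Vanishing}
A local density vanishes when $Q$ is odd. On a nilmanifold as in (ii), we use a left-invariant adapted frame and parallel orthonormal frames of $F$. By homogeneity, the generators do not depend on $\eps$ in the rescaled charts. So $P_{i,x}=0$ for all $i\geq1$, and every local density vanishes. This proves (ii).\qed

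\section{Contact three-manifolds}\label{sec_contact}

We now prove Part (iii). Here $Q=4$ and we are in case (B).

\subsection{Reduction to two constants}

We use frames $X,Y,Z$ with $X,Y$ orthonormal in $\ker\theta$ and $\theta([X,Y])=1$, and parallel orthonormal frames of $F$. Then $\alpha$ is $\rk(F)$ times the density for the trivial line bundle, and the operators $P_{0,x}$ are the same at all points of all such manifolds. The higher $P_{i,x}$ are polynomial in the jets of the connection form and the torsion of the Tanaka--Webster connection.

Since $\alpha$ does not depend on the frame, we may compute it in a frame which is radially parallel from $x$. As in \cite{BGS,RuSe}, it follows that $\alpha$ is a universal rotation-invariant polynomial of weight four in the Webster curvature $R$, the torsion $A$ and their covariant derivatives. Both $R$ and $A$ have weight two. The invariant quadratic terms are $R^2$ and $|A|^2$, and the linear terms are divergences. So there are universal constants $C_1,C_2$ such that
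\begin{equation}\label{eq_C1C2}
\log\frac{\|\cdot\|_{\rm an}}{\|\cdot\|_{\rm R}}=\rk(F)\int_M\big(C_1R^2+C_2|A|^2\big)\,dx .
\end{equation}

\subsection{A family of homogeneous examples}

Let $M=SO(3)$, with left-invariant fields satisfying $[X,Y]=Z$, $[Y,Z]=X$, $[Z,X]=Y$. Let $g_t$ be the metric with orthonormal frame $e^tX,e^{-t}Y,Z$. Its volume is $8\pi^2$, and $|A|=|\sinh2t|$. For $t=0$ the curvature $R$ is a non-zero constant.

Let $F$ be the non-trivial flat line bundle. It is acyclic, and the cellular complex of $\bR P^3$ with coefficients in $F$ has differentials $\pm2,0,\pm2$. Thus $\log\|1\|_{\rm R}=-2\log2$.

We identify $E^2$ with $E^1$ by the Hodge star. For $t=0$, the map $\iota$ extends a horizontal form with components $(u,v)$ by the value $Xv-Yu$ on $Z$. This gives
$$
D_0=\begin{pmatrix}X\\Y\end{pmatrix},\qquad
D_1=\begin{pmatrix}-Y^2-1&YX-Z\\XY+Z&-X^2-1\end{pmatrix}.
$$
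For $g_t$, these operators become $D_0(t)=e^{t\tau}D_0$ and $D_1(t)=e^{-t\tau}D_1e^{-t\tau}$, where $\tau={\rm diag}(1,-1)$. By duality, $D_2(t)$ has the same singular values as $D_0(t)$. Hence $\log\|1\|_{\rm an}=z_t'(0)$, where
$$
z_t(s)=\Tr'\big(D_0(t)D_0(t)^*\big)^{-s}-\Tr'|D_1(t)|^{-s}.
$$

Derivatives in $t$ commute with the continuation in $s$. To see this, write $\chi=\chi\psi^i$, with $\psi\in C_c^\infty(\bR)$ equal to $1$ on the support of $\chi$. In the $i$-th derivative of $\chi(\cD_\eps)$ with respect to $t$, each term has an undifferentiated, hence smoothing, factor. The other factors are admissible by the Helffer--Sj\"ostrand formula. So the $t$-derivatives of \eqref{eq_sq} have expansions which are locally uniform in $t$, and we may differentiate their Mellin transforms.

\subsection{The second variation}

Let $\mathbb H=\frac12+\bN_0$. The sections of $F$ decompose into the representations of $SU(2)$ of spin $j\in\mathbb H$, each with multiplicity $2j+1$. Fix $j$, let $(v_k)_{|k|\leq j}$ be an orthonormal basis with $iZv_k=kv_k$, and put
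$$
e_\pm=\tfrac1{\sqrt2}(1,\pm i),\qquad \lambda_m=j(j+1)-m^2 .
$$
We give $v_k\otimes e_\pm$ the total weight $m=k\pm1$. The operator $D_0$ sends $v_m$ to a vector of total weight $m$ and squared norm $\lambda_m$. By rotation invariance, $D_1$ preserves the total weight. From its matrix we compute
\begin{equation}\label{eq_diag}
\langle D_1(v_k\otimes e_\pm),v_k\otimes e_\pm\rangle=\tfrac12(\lambda_k-2\mp3k)=\tfrac12(\lambda_m\mp m).
\end{equation}
Let $\Pi$ be the projection onto the range of $D_0$. Since $D_1D_0=0$, taking traces in \eqref{eq_diag} shows that, in total weight $m$,
$$
D_0D_0^*=\lambda_m\Pi,\qquad D_1=\lambda_m(1-\Pi).
$$
Here $\Pi$ has rank one for $|m|\leq j$, and $1-\Pi$ has rank one for $|m|\leq j-1$ and for $|m|=j+1$. Otherwise they vanish. As $\lambda_j=j$ and $\lambda_{j+1}=-(j+1)$, we find
$$
z_0(s)=\sum_{j\in\mathbb H}2(2j+1)\big(j^{-s}-(j+1)^{-s}\big)=4\sum_{m\in\mathbb H}m^{-s}=4(2^s-1)\zeta_{\rm Riem}(s).
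$$
So $z_0(0)=0$ and $z_0'(0)=-2\log2=\log\|1\|_{\rm R}$. This gives $C_1=0$, in agreement with \cite{RuSe}.

Put $\eta=\tanh2t$, and let $\lambda$ be multiplication by $\lambda_m$ in total weight $m$. The non-zero eigenvalues of $D_0(t)D_0(t)^*$ and of $D_1(t)$ are $\cosh2t$ times those of
$$
\lambda\,\Pi(1+\eta\tau)\Pi\qquad\mbox{and}\qquad\lambda\,(1-\Pi)(1-\eta\tau)(1-\Pi).
$$
The matrix $\tau$ exchanges $v_k\otimes e_+$ and $v_k\otimes e_-$, so it couples the total weights $k+1$ and $k-1$. By \eqref{eq_diag},
$$
p_\pm:=\|\Pi(v_k\otimes e_\pm)\|^2=\frac12\pm\frac{k\pm1}{2\lambda_{k\pm1}} .
$$
The corresponding entries of the two compressions of $\tau$ have squared moduli $p_+p_-$ and $(1-p_+)(1-p_-)$, and
$$
\lambda_{k+1}\lambda_{k-1}\big(p_+p_--(1-p_+)(1-p_-)\big)=j(j+1)+k^2-1 .
$$
Let $\varphi(y)=|y|^{-s}$, and note that $\lambda_{k-1}-\lambda_{k+1}=4k\neq0$. Second order perturbation theory gives
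\begin{equation}\label{eq_second}
z_t(s)=(\cosh2t)^{-s}\big(z_0(s)+\eta^2S(s)+O(\eta^3)\big),
\end{equation}
where
$$
S(s)=\sum_{j\in\mathbb H}(2j+1)\sum_{|k|\leq j}\big(j(j+1)+k^2-1\big)\frac{\varphi'(\lambda_{k-1})-\varphi'(\lambda_{k+1})}{4k}.
$$
Termwise differentiation is legitimate for large $\Re s$. Indeed, in spin $j$ the matrices are $O(j^2)$ and their non-zero eigenvalues have modulus at least $cj$.

In the inner sum we collect the terms containing $\lambda_{\pm m}$, for $m\in\mathbb H$. They add up to
$$
\frac{s\,\lambda_m^{-s}}{m^2-1}\quad(m\leq j-1),\qquad
\frac{s(2j-1)}{2(j-1)}\,j^{-s}\quad(m=j),\qquad
-\frac{s(2j-1)}{2j}\,(j+1)^{-s}\quad(m=j+1).
$$
Summing over $j$ first, we obtain
\begin{equation}\label{eq_S}
\frac{S(s)}s=z_0(s)+\sum_{m\in\mathbb H}\frac{\Sigma_m(s)+m^{-s}}{m^2-1},\qquad
\Sigma_m(s)=\sum_{j\geq m}(2j+1)\big(j(j+1)-m^2\big)^{-s}.
\end{equation}

\begin{lemma}\label{lem_EM}
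We have $\Sigma_m(s)=2m^{1-s}(1-2^{-s})\zeta_{\rm Riem}(s)+r_m(s)$, where $r_m$ is holomorphic for $\Re s>-\frac12$. Moreover $r_m(s)=O(m^{-\Re s})$ locally uniformly in $s$, and $r_m(0)=\frac13$.
\end{lemma}

\begin{proof}
Let $\mu_0(y)=m(2y+1)$, $\mu(y)=\mu_0(y)+y(y+1)$ and $\psi=\mu'\mu^{-s}-\mu_0'\mu_0^{-s}$. For $\Re s>1$, we have $r_m(s)=\sum_{y\in\bN_0}\psi(y)$ and $\int_0^\infty\psi=0$. By the Euler--Maclaurin formula,
$$
r_m(s)=\tfrac12\psi(0)-\tfrac1{12}\psi'(0)+\tfrac16\int_0^\infty\tilde B_3(y)\,\psi'''(y)\,dy ,
$$
where $\tilde B_3$ is the periodic Bernoulli function. Put $a=\Re s$. For $y\leq m$, factoring out $\mu_0'\mu_0^{-s}$ gives $\psi^{(i)}=O(m^{-a}(1+y)^{1-a-i})$. For $y\geq m$, we have $\psi'''=O(y^{-2a-2}+m^{1-a}y^{-a-3})$. This gives the continuation and the bound. At $s=0$ we have $\psi=2y+1$, so $r_m(0)=\frac12-\frac16$.
\end{proof}

We insert Lemma \ref{lem_EM} in \eqref{eq_S}. The series $\sum_{m\in\mathbb H}(m^2-1)^{-1}$ telescopes to $0$, so the terms $r_m(s)+m^{-s}$ contribute nothing at $s=0$. The series $\sum_{m\in\mathbb H}m^{1-s}/(m^2-1)$ has a simple pole at $0$ with residue $1$. Since $z_0(0)=0$, we obtain $S(0)=0$ and
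$$
S'(0)=\lim_{s\to0}\frac{2(1-2^{-s})\zeta_{\rm Riem}(s)}s=-\log2 .
$$
By \eqref{eq_second}, the left-hand side of \eqref{eq_C1C2} for $g_t$ is $-4t^2\log2+O(t^3)$. The right-hand side is $8\pi^2C_2\sinh^22t$. Therefore $C_2=-\log2/(8\pi^2)$, which completes the proof of Theorem \ref{thm_main}.\qed

\end{document}
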